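\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}

\newcommand{\CC}{\mathbb C}
\newcommand{\Af}{\mathbb A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\bW}{\mathbf W}
\newcommand{\fI}{\mathfrak I}
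\DeclareMathOperator{\Mix}{Mix}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}

\title{Decomposing Tensor Varieties from Statistics\\ in Arbitrarily Many Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A class of discrete statistical models that is closed under grouping and local processing of its variables defines a $\Delta$-variety in the sense of Snowden. We prove that every $\Delta$-variety is cut out by finitely many equations up to these operations, and hence in a degree independent of the number of variables and of their state spaces. This was known when the flattening ranks or the number of variables are bounded. We also show that the irreducible components come in finitely many types, and we determine the form of their dimensions. Finally, a single nontrivial equation forces a hidden variable: every proper $\Delta$-variety of tensors lies in a latent class model, with complex parameters, that has boundedly many classes and boundedly many contaminated coordinates.
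\end{abstract}

\section{Introduction}

\paragraph{Motivation.}
The algebraic study of a model with hidden variables asks for its equations, its irreducible components and their dimensions. Alexandersson, Alexandr, Liwski, Mohammadi and Semnani~\cite{AALMS} find all three for families of conditional independence (CI) models with three observed variables. Their answers are uniform in the sizes of the state spaces: the equations are minors, the components fall into combinatorial types, and the dimensions have closed formulas. We show that uniformity of this kind holds for a large class of models, even when the number of observed variables grows.

\paragraph{From conditional independence to tensors.}
Let $X_1,\dots,X_p$ and $Z$ be observed variables with $n_1,\dots,n_p$ and $c$ states. Their joint distribution is a $c$-tuple of tensors in $\CC^{n_1}\otimes\dots\otimes\CC^{n_p}$. If $H$ is hidden and has $r$ states, the statement $X_S\mathrel{\perp\!\!\!\perp}X_{[p]\setminus S}\mid\{Z,H\}$ bounds by $r$ the rank of a \emph{flattening} of each tensor, that is, of the matrix obtained by grouping its factors into $S$ and $[p]\setminus S$.

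\paragraph{The models.}
We consider classes of distributions closed under four operations on the $X_i$: permuting them, grouping several into one, passing one through a noisy channel, and conditioning one to lie in a subset of its states. Up to scaling, the last two operations give all substochastic matrices, and these are Zariski dense among all matrices. This leads to the following definition.

\subsection{Definitions}

All varieties are reduced and defined over $\CC$. They may be reducible or empty. For a family of vector spaces $(V_i)$ we write $V_S=\bigotimes_{i\in S}V_i$.

\begin{definition}
A \emph{format} is a nonempty finite family $\bV=(V_i)_{i\in I}$ of nonzero finite-dimensional vector spaces. A \emph{coarsening} $\phi:\bV\to\bW=(W_j)_{j\in J}$ consists of a surjection $\kappa:I\to J$ and linear maps $\phi_j:V_{\kappa^{-1}(j)}\to W_j$. Put $\cT^c(\bV)=V_I\otimes\CC^c$, so that $\phi$ induces a linear map $\cT^c(\bV)\to\cT^c(\bW)$. A \emph{$\Delta$-variety} $\cX\subseteq\cT^c$ is a choice of closed subsets $\cX(\bV)\subseteq\cT^c(\bV)$ that is preserved by all coarsenings.
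\end{definition}

The notion and its name are due to Snowden~\cite{Sn}. The letter is unrelated to the hypergraph $\Delta$ of~\cite{AALMS}.

\begin{definition}
Let $\Mix_{r,k}(\bV)$ be the set of tensors
\[
\sum_{h=1}^r\ \sum_{S\subseteq I,\ |S|\le k}T_{h,S}\otimes\bigotimes_{i\notin S}v_{h,i},
\qquad T_{h,S}\in V_S,\quad v_{h,i}\in V_i .
\]
\end{definition}

With nonnegative parameters this is a \emph{contaminated latent class model}. One draws a hidden class $h$ and a hidden set $S$ of at most $k$ coordinates. The coordinates in $S$ follow an arbitrary law. The others are drawn independently, with laws that depend only on $h$.

\begin{example}
The Zariski closure of $\Mix_{r,k}$ is a $\Delta$-variety. For $k=0$ it is the $r$th secant variety of the Segre variety. For $k\ge2$ it contains all matrices, so its flattening ranks are unbounded. The CI variety of~\cite{AALMS} is a $\Delta$-variety as well: take $Z=(Y_1,Y_2)$ and let their variable $X$ be the vector $(X_1,\dots,X_p)$. Intersections, finite unions and closures of sums of $\Delta$-varieties are $\Delta$-varieties, and every set of tensors generates one.
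\end{example}

\subsection{Contributions}

\begin{question}\label{q:main}
Does every $\Delta$-variety have a finite description, valid in all formats, of its equations, components and dimensions?
\end{question}

Two cases of the question on equations are known. Draisma and Kuttler~\cite{DK} treat tensors of any order whose flattenings have bounded rank; see also~\cite{Dr14}. Draisma's theorem on polynomial functors~\cite{Dr19} treats tensors of any rank and bounded order. To our knowledge the general case was open. We answer Question~\ref{q:main} with neither bound.

\paragraph{Outline of the strategy.}
Write each factor as $\CC\oplus U_i$, so that a tensor has a component in $U_S$ for every set $S$ of factors. We differentiate an equation with $q$ factors along a family of coarsenings. On an open set, this expresses the components with $|S|\ge q$ through smaller ones. What remains is a collection of \emph{off-diagonal tensors} of bounded order, on which grouping acts by direct sums. A second elimination argument decomposes varieties of such collections into finitely many cells.

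\paragraph{Main results.}

\begin{maintheorem}\label{A}
For every $c$, each descending chain of $\Delta$-varieties in $\cT^c$ stabilizes. Moreover, every $\Delta$-variety $\cX\subseteq\cT^c$ has the following properties.
\begin{enumerate}
\item There are finitely many polynomials $f_a$, each on some $\cT^c(\bW^a)$, such that $T\in\cX(\bV)$ if and only if $f_a(\phi T)=0$ for all $a$ and all coarsenings $\phi:\bV\to\bW^a$. In particular, $\cX(\bV)$ is cut out in a degree independent of $\bV$.
\item There is an $n$ such that $T$ lies in $\cX$ if and only if this holds for everything obtained from $T$ by mapping between $1$ and $n$ factors linearly to $\CC^n$ and contracting each other factor with a covector.
\end{enumerate}
\end{maintheorem}

\begin{maintheorem}\label{B}
For every $\Delta$-variety $\cX\subseteq\cT^c$ there are a constant $C$ and finitely many irreducible varieties $B_j$ with the following properties.
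\begin{enumerate}
\item The variety $\cX(V_1,\dots,V_p)$ has at most $Cp^C$ irreducible components. If all $V_i$ are equal, the components form at most $C$ orbits under permutations of the factors.
\item Every component is birational to the product of some $B_j$ and an affine space.
\item Suppose that no $\cX(\bV)$ is empty. For each $n$ there are $\nu\in\{0,\dots,c\}$ and a polynomial $Q$ of degree at most $C$ such that, with $p$ factors,
\[
\dim\cX(\CC^n,\dots,\CC^n)=\nu\,n^p+Q(p)\qquad\text{for all large }p.
\]
\end{enumerate}
\end{maintheorem}

\begin{maintheorem}\label{C}
For a $\Delta$-variety $\cX\subseteq\cT^1$ the following are equivalent:
\begin{enumerate}
\item[\rm(i)] $\cX(\bV)\ne\cT^1(\bV)$ for some format $\bV$;
\item[\rm(ii)] there are $r,k$ such that $\cX(\bV)\subseteq\Mix_{r,k}(\bV)$ for every format $\bV$;
\item[\rm(iii)] $\dim\cX(\CC^2,\dots,\CC^2)$ is bounded by a polynomial in the number of factors.
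\end{enumerate}
\end{maintheorem}

No closure is taken in (ii). Applying Theorem~\ref{C} to the closure of the cone over a class of distributions gives its statistical form.

\begin{corollary}
Consider a class of distributions of discrete random vectors that is closed under the four operations above. Suppose that one nonzero homogeneous polynomial vanishes on all its members of one format. Then there are $r$ and $k$ such that every member, in any number of variables, has a contaminated latent class representation with $r$ classes, at most $k$ contaminated coordinates, and complex parameters.
\end{corollary}

All results are set-theoretic, and we give no explicit constants. The number $c$ is fixed, so we do not decompose the variety of~\cite{AALMS} as its grid grows.

\paragraph{Outline of the paper.}
Section~\ref{s:off} treats off-diagonal tensors. Theorems~\ref{A}, \ref{B} and~\ref{C} are proved in Sections~\ref{s:eq}, \ref{s:comp} and~\ref{s:hidden}. Section~\ref{s:rel} shows that grouping is needed and records the origins of the methods.

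\section{Decomposition of off-diagonal varieties}\label{s:off}

In this section we prove the chain condition and a decomposition theorem for an auxiliary class of varieties.

\subsection{Bad sequences}

Let $\cF$ be a functor from a category to affine varieties. A \emph{point} is an element of some $\cF(\bU)$, and a \emph{function} is a regular function on some $\cF(\bW)$. A function $f$ is an \emph{equation for} a point $y$ if $f(\phi y)=0$ for all morphisms $\phi:\bU\to\bW$. The points for which given functions are equations form a closed subfunctor.

\begin{definition}
For a sequence of points $y_n\in\cF(\bU_n)$, let $\fI(\bW)$ be the ideal of functions on $\cF(\bW)$ that are equations for all but finitely many $y_n$. The sequence is \emph{bad} if for each $n$ there is $g_n\in\fI(\bU_n)$ with $g_n(y_n)\ne0$.
\end{definition}

Subsequences of bad sequences are bad. A bad sequence in a closed subfunctor is bad in $\cF$, because functions extend. A strictly descending chain of closed subfunctors $\cX_n$ gives a bad sequence $y_n\in\cX_n\setminus\cX_{n+1}$. So if $\cF$ has no bad sequence, then descending chains stabilize, and every closed subfunctor is defined by finitely many equations.

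Suppose that $\cF=\cF'\times\cL$, where $\cL$ is a functor to finite-dimensional vector spaces. Call a family of ideals \emph{$\cL$-stable} if it is preserved by all derivatives in the directions of $\cL$.

\begin{lemma}\label{l:stable}
If the ideals $\fI$ of a bad sequence are $\cL$-stable, then its projection to $\cF'$ is bad. If the vanishing ideals of a closed subfunctor $\cX$ are $\cL$-stable, then $\cX=\cX'\times\cL$ with $\cX'$ closed in $\cF'$.
\end{lemma}

\begin{proof}
View a function as a polynomial on $\cL(\bW)$ with coefficients in $\CC[\cF'(\bW)]$. By Taylor's formula, an $\cL$-stable ideal contains the coefficients of each of its elements. This gives the second claim. For the first, replace $g_n$ by a coefficient that does not vanish at $y_n$.
\end{proof}

\subsection{Off-diagonal tensors}

\begin{definition}
Fix a finite set $A$ of \emph{marked} indices. An \emph{$A$-format} is a family $\bU=(U_i)_{i\in A\sqcup I}$ of finite-dimensional spaces, where $I$ is a finite set of \emph{free} indices. Here $I$ may be empty and the spaces may be zero. A morphism $\phi:\bU\to\bU'$ consists of a subset $I_0\subseteq I$, a surjection $\kappa:I_0\to I'$ extended by the identity on $A$, and linear maps $\phi_i:U_i\to U'_{\kappa(i)}$ for $i\in A\sqcup I_0$. The indices in $I\setminus I_0$ are \emph{deleted}.
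\end{definition}

\begin{definition}
An \emph{$A$-signature} $M$ assigns a finite-dimensional space $M_E$ to each nonempty finite set $E=D\sqcup S$ with $D\subseteq A$ and $S\cap A=\emptyset$, functorially in bijections of $S$. It is \emph{bounded} if $M_E=0$ for large $|S|$. Put
\[
\Af^M(\bU)=\bigoplus_{\emptyset\ne E\subseteq A\sqcup I}M_E\otimes U_E .
\]
A morphism sends the summand $E$ to the summand $\kappa(E)$ by $\kappa_*\otimes\bigotimes_{i\in E}\phi_i$ if $\kappa$ is defined and injective on $E$. Otherwise it kills that summand. An \emph{off-diagonal variety} is a closed subfunctor of $B\times\Af^M$, where $M$ is bounded and $B$ is an affine variety on which morphisms act trivially.
\end{definition}

\begin{example}
Let $A=\emptyset$, let $M_E=\CC$ for $|E|=2$, and let $M_E=0$ otherwise. A point of $\Af^M$ is a symmetric block matrix without its diagonal blocks. Merging two indices discards the block between them.
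\end{example}

We will need to mark new indices. Let $O$ be an $A$-format with index set $A'=A\sqcup J$. For an $A'$-format $\bU$ with free set $I$, let $O\oplus\bU$ be the $A$-format with free set $J\sqcup I$ and spaces $O_a\oplus U_a$ for $a\in A'$ and $U_i$ for $i\in I$. Expanding the tensor products gives, naturally in $\bU$,
\begin{equation}\label{e:shift}
\Af^M(O\oplus\bU)=\Af^M(O)\times\Af^{M'}(\bU),\qquad
M'_E=\bigoplus_{F\subseteq A'\setminus E}M_{E\sqcup F}\otimes O_F .
\end{equation}
We write $y|_O$ for the projection of a point $y$ to $B\times\Af^M(O)$. It is induced by a morphism $O\oplus\bU\to O$.

Let $M\ne0$ be bounded. Let $(k,d)$ be the lexicographically largest pair $(|S|,|D|)$ with $M_{D\sqcup S}\neq0$, and put $\mu=\sum_{|D|=d}\dim M_{D\sqcup S}$ for one set $S$ with $|S|=k$. The \emph{size} of $M$ is $(k,d,\mu)$. Sizes are well-ordered lexicographically, and we declare the zero signature smallest.

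A \emph{leading summand} is a direct summand $R$ of $M$ supported on the sets $D_0\sqcup S$ with $|S|=k$, for one $D_0$ with $|D_0|=d$, such that $R_{D_0\sqcup S}$ is irreducible under permutations of $S$. It exists by Maschke's theorem. By~\eqref{e:shift} and the maximality of $(k,d)$, the $A'$-signature $M'$ has the same largest pair as $M$ and the same nonzero spaces there. Hence $R$ is also a summand of $M'$, and both $M/R$ and $M'/R$ have smaller size than $M$.

\subsection{Eliminating a leading summand}

The next lemma adapts the elimination step of~\cite{Dr19}.

\begin{lemma}\label{l:elim}
Let $\cX\subseteq B\times\Af^M$ be an off-diagonal variety and $R$ a leading summand. Let $f$ be a function on $B\times\Af^M(\bW)$ vanishing on $\cX(\bW)$. Let $h$ be its derivative in a direction $r\otimes w$, where $r\in R_{E_0}$ and $w=\bigotimes_{i\in E_0}w_i$. For a morphism $\psi:O\to\bW$ define the \emph{chart}
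\[
\cX_\psi(\bU)=\{y\in\cX(O\oplus\bU):h(\psi(y|_O))\neq0\}.
\]
\begin{enumerate}
\item[\rm(i)] Each chart is isomorphic to an off-diagonal variety whose signature has smaller size than $M$.
\item[\rm(ii)] Finitely many charts contain, up to isomorphism of $A$-formats, all points of $\cX$ for which $h$ is not an equation.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $B'\subseteq B\times\Af^M(O)$ be the affine open set $h\circ\psi\ne0$. Then $\cX_\psi$ is closed in $B'\times\Af^{M'}$. We show that its projection to $B'\times\Af^{M'/R}$ is a closed embedding. Write a point as $y=(b,(y_E))$, with $b=y|_O$ and $y_E\in M'_E\otimes U_E$.

Fix $E=D_0\sqcup S$ with $S\subseteq I$ and $|S|=k$. Fix also covectors $\lambda_i\in U_i^*$ for $i\in E$, and a bijection $\sigma:E\to E_0$ that is the identity on $D_0$. Extend $\psi$ to a morphism $\psi_t:O\oplus\bU\to\bW$ as follows. For $i\in E$, send $i$ to $\sigma(i)$ and $u\in U_i$ to $t_i\lambda_i(u)w_{\sigma(i)}$. Kill $U_a$ for the other $a\in A'$, and delete $I\setminus S$. With $t^{E'}=\prod_{i\in E'}t_i$ we get
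\[
\psi_ty=\psi b+\sum_{\emptyset\neq E'\subseteq E}t^{E'}z_{E'},
\]
where $z_{E'}$ is linear in $y_{E'}$. Since $M'_E=M_E$, we have $z_E=\sigma_*(\lambda y_E)\otimes w$, where $\lambda y_E\in M_E$ is the contraction of $y_E$ with the $\lambda_i$.

Define $\ell_b\in R_{E_0}^*$ by $\ell_b(r')=df_{\psi b}(r'\otimes w)$, and let $y_E^R$ be the $R$-component of $y_E$. The coefficient of $t^E$ in the identity $f(\psi_ty)=0$ shows that
\[
\ell_b\bigl(\sigma_*(\lambda y^R_E)\bigr)
\]
agrees on $\cX_\psi(\bU)$ with a regular function of $b$, of $y_E-y_E^R$, and of the $y_{E'}$ with $E'\subsetneq E$. The projection retains all of these.

For each $b\in B'$ we have $\ell_b(r)=h(\psi b)\neq0$. By irreducibility, the forms $\ell_b\circ\sigma_*$ span $R_E^*$ as $\sigma$ varies. By Nakayama's lemma they generate the $\CC[B']$-module $\CC[B']\otimes R_E^*$. Thus every coordinate of $y_E^R$ is a regular function of the retained coordinates on $\cX_\psi(\bU)$, as required.

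(ii) Suppose $h(\phi y)\ne0$. Multiply $\phi_i$ by a variable $t_i$ for each free index $i$ that is not deleted. Then $h(\phi y)$ becomes a nonzero polynomial in $t$ of degree at most $k\deg h$. Choose one of its monomials and set the variables not occurring in it to zero. The polynomial remains nonzero at suitable values of the other variables.

Setting $t_i=0$ has the same effect as deleting $i$. We delete these indices, keeping one in each fiber where this is needed for surjectivity. The new morphism factors as $y\mapsto\psi(y|_O)$, where $O$ consists of the quotients by $\ker\phi_i$ at the remaining indices, and we choose splittings of these quotients. The number and the dimensions of these spaces are bounded, so finitely many $O$ occur up to isomorphism. For each $O$, finitely many of the open sets $h\circ\psi\ne0$ cover their union in the Noetherian space $\cX(O)$.
\end{proof}

\begin{theorem}\label{t:off}
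If $M$ is bounded, then $B\times\Af^M$ has no bad sequence.
\end{theorem}

\begin{proof}
We use induction on the size of $M$, for all $A$ and $B$ at once. Let $(y_n)$ be bad.

If $M=0$, pass to a subsequence in which the number of free indices does not decrease. Then there are morphisms $\bU_m\to\bU_n$ for $m>n$, so $g_n$ vanishes at almost all $y_m\in B$. The closures in $B$ of the tails of the sequence stabilize. Hence $g_n(y_n)=0$ for large $n$, a contradiction.

Otherwise let $R$ be a leading summand. By Lemma~\ref{l:stable} and induction, $\fI$ is not $\Af^R$-stable. So some $f\in\fI$ has a derivative $h\notin\fI$ of the kind in Lemma~\ref{l:elim}. After passing to a subsequence, $f$ is an equation for every $y_n$ and $h$ is an equation for none. Apply that lemma to the variety of all points for which $f$ is an equation. A further subsequence lies in one chart. It is bad there, since morphisms of $A'$-formats induce morphisms of $A$-formats. This contradicts part (i) and the induction hypothesis.
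\end{proof}

\subsection{Decomposition into cells}

\begin{definition}\label{d:cell}
A \emph{cell} of an off-diagonal variety $\cX$ consists of an $A$-format $O$ with index set $A'$, an irreducible affine variety $B'$, an $A'$-signature $N$, and locally closed embeddings
\[
\Psi_\bU:B'\times\Af^N(\bU)\longrightarrow\cX(O\oplus\bU),
\]
natural in $\bU$. They are given either for all $A'$-formats (an \emph{infinite} cell) or only for those without free indices (a \emph{finite} cell). A \emph{copy} of the cell in $\cX(\bW)$ is the image of $\Psi_\bU$ transported by an isomorphism $O\oplus\bU\cong\bW$. A set of cells \emph{covers} $\cX$ if every point of every $\cX(\bW)$ lies in a copy and every irreducible component is the closure of a copy.
\end{definition}

\begin{proposition}\label{p:cells}
Every off-diagonal variety is covered by finitely many cells with bounded signatures.
\end{proposition}

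\begin{proof}
We use induction on the size of $M$, and then Noetherian induction on $\cX$, which Theorem~\ref{t:off} permits.

If $M=0$, then $\cX(\bU)=B_p\subseteq B$ depends only on the number $p$ of free indices. The $B_p$ decrease, so they are constant for $p\ge p_0$. For $p\le p_0$, let $O$ have $p$ free indices and zero spaces, and take one cell for each component of $B_p$. These cells are finite for $p<p_0$ and infinite for $p=p_0$.

Now let $R$ be a leading summand. If the ideals of $\cX$ are $\Af^R$-stable, then $\cX=\cX'\times\Af^R$, and induction applies to $\cX'$. By~\eqref{e:shift}, the product of a cell of $\cX'$ with $\Af^R(O\oplus\bU)$ is a cell of $\cX$.

Otherwise choose $f$ and $h$ as in Lemma~\ref{l:elim}, with $h$ not vanishing on $\cX(\bW)$. The points for which $h$ is an equation form a variety $\cY\subsetneq\cX$. By induction, $\cY$ and the finitely many charts are covered by finitely many cells. These are cells of $\cX$, since $O\oplus(O'\oplus\bU)=(O\oplus O')\oplus\bU$, and their copies contain all points. A component of $\cX(\bW)$ either is a component of $\cY(\bW)$ or meets a chart. Charts are open, so in the second case it is the closure of a component of that chart.
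\end{proof}

\section{Defining equations of $\Delta$-varieties}\label{s:eq}

We now return to tensors and deduce Theorem~\ref{A} from Theorem~\ref{t:off}.

Let $O=(O_a)_{a\in A}$ be a format and $\bU$ an $A$-format with free set $I$. Let $O\boxplus\bU$ be the format with $V_a=O_a\oplus U_a$ for $a\in A$ and $V_i=\CC\oplus U_i$ for $i\in I$. Write $\epsilon_i:V_i\to\CC$ for the projection. Then
\begin{equation}\label{e:P}
\cT^c(O\boxplus\bU)=\cT^c(O)\times\Af^{P}(\bU)^c,\qquad P_E=P(O)_E=O_{A\setminus E}.
\end{equation}
The signature $P$ is not bounded. We denote the first component of $T$ by $T|_O$. Coordinates on the summand $E$ have \emph{weight} $|E\cap I|$, and those of $T|_O$ have weight zero.

Every morphism of $A$-formats acts on~\eqref{e:P} as a coarsening. Indeed, a deleted index $i$ is grouped with a marked one and contracted with $\epsilon_i$. On a fiber $G=\kappa^{-1}(j)$ we use the map $\bigotimes_{i\in G}(\CC\oplus U_i)\to\CC\oplus U'_j$ that fixes $\CC$, equals $\phi_i$ on $U_i$, and kills $U_S$ for $|S|\geq2$. Likewise, $T\mapsto T|_O$ is a coarsening.

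\subsection{Reduction to boundedly many factors}

\begin{lemma}\label{l:restrict}
Given $c$ and formats $\bW^1,\dots,\bW^s$, with $s\ge0$, there is a finite list of formats with the following property. For every $T\in\cT^c(\bV)$ and all coarsenings $\phi^a:\bV\to\bW^a$, there are an $O$ in the list, an identification $\bV=O\boxplus\bU$, and coarsenings $\psi^a:O\to\bW^a$ such that $\phi^aT=\psi^a(T|_O)$ for all $a$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $L\subseteq V_G$ have dimension at most $d$. We claim that for generic $\epsilon\in\prod_{i\in G}V_i^*$ there is $G'\subseteq G$ with $|G'|\le d$ such that contraction with the $\epsilon_i$ for $i\notin G'$ is injective on $L$; compare \cite[Section~4]{DK}.

Let $K_{G'}(\epsilon)\subseteq L$ be the kernel of this contraction. It contains $K_{G'\cup\{i\}}(\epsilon)$, which does not depend on $\epsilon_i$. Suppose that equality holds generically for all $i\notin G'$. Then the rational map $\epsilon\mapsto K_{G'}(\epsilon)$ to a Grassmannian depends on no $\epsilon_i$, so it is constant. Its value is killed by all contractions with pure covectors, hence is zero. So while the generic kernel is nonzero, we can lower its dimension by adding one index. This proves the claim.

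Since pure covectors span $V_{G'}^*$, we may follow the contraction by a product of linear maps $V_i\to\CC^d$, $i\in G'$, and remain injective on $L$. Call a composite of this shape \emph{$\epsilon$-simple}.

\textbf{Step 2.} Consider one coarsening $\phi$ to $(W_1,\dots,W_q)$, with fibers $G_1,\dots,G_q$, and put $d=c\dim W_{[q]}$. Call $\epsilon\in\prod_iV_i^*$ \emph{adapted} if $\phi T=\phi'T$ for some $\phi'$ with the same fibers whose maps all factor through $\epsilon$-simple maps.

Applying $\phi_2,\dots,\phi_q$ to $T$ gives an element of $L\otimes W_2\otimes\dots\otimes W_q\otimes\CC^c$, with $L\subseteq V_{G_1}$ of dimension at most $d$. For generic $(\epsilon_i)_{i\in G_1}$, Step~1 lets us replace $\phi_1$ by a map that agrees with it on $L$ and factors through an $\epsilon$-simple map. This does not change $\phi T$. Treating $G_2,\dots,G_q$ in turn shows that the adapted $\epsilon$ are dense. They form a constructible set by Chevalley's theorem, so they contain a dense open set.

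\textbf{Step 3.} Choose $\epsilon$ adapted to every $\phi^a$, with all $\epsilon_i\neq0$. Let $A$ consist of all the sets $G'$ used and one index from each fiber of each $\phi^a$. If $s=0$, let $A$ be any singleton. For $i\in A$, let $O_i$ be the quotient of $V_i$ by the common kernel of $\epsilon_i$ and of the maps $V_i\to\CC^d$ used. Split these quotients, and split $\epsilon_i$ for $i\notin A$. Every modified coarsening now factors through $T\mapsto T|_O$. Both $|A|$ and the $\dim O_i$ are bounded in terms of the given data.
\end{proof}

\subsection{Eliminating coordinates of large weight}

We allow an affine variety $B$ of parameters, on which coarsenings act trivially. For a function $f$ on $B\times\cT^c(\bW)$ and a tensor $w$ of format $\bW$, define the \emph{gradient}
\[
\nabla_wf(y)\in(\CC^c)^*,\qquad \xi\longmapsto df_y(w\otimes\xi).
\]

\begin{lemma}\label{l:weight}
Let $\bW$ have $q$ factors, let $w=w_1\otimes\dots\otimes w_q$, and let $\psi:O\to\bW$ be a coarsening. In the format $O\boxplus\bU$, let $S\subseteq I$ with $|S|\ge q$, and let $\alpha$ and $\lambda$ be pure covectors on $V_A$ and $U_S$. Write $T(\alpha,\lambda)\in\CC^c$ for the contraction of $T$ with $\alpha$, $\lambda$ and the $\epsilon_i$ for $i\in I\setminus S$. On the points $y=(b,T)$ for which $f$ is an equation,
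\[
\bigl\langle\nabla_wf(\psi(y|_O)),\,T(\alpha,\lambda)\bigr\rangle
\]
agrees with a regular function of $b$ and the coordinates of weight less than $|S|$.
\end{lemma}

\begin{proof}
Let $A_1,\dots,A_q$ be the fibers of $\psi$, and split $S$ into nonempty sets $S_1,\dots,S_q$. Contract each $i\in I\setminus S$ with $\epsilon_i$. Map the group $A_j\cup S_j$ to $W_j$ by
\[
(\psi_j\circ\mathrm{pr})\otimes\epsilon_{S_j}+t_j\,(\alpha_{A_j}\otimes\lambda_{S_j})\,w_j,
\]
where $\mathrm{pr}$ is the projection $V_{A_j}\to O_{A_j}$. This coarsening sends $T$ to $\sum_{L\subseteq[q]}t^LT^{(L)}$. Here $T^{(\emptyset)}=\psi(T|_O)$ and $T^{([q])}=w\otimes T(\alpha,\lambda)$. For $L\ne[q]$, the tuple $T^{(L)}$ is linear in the coordinates of weight $\sum_{j\in L}|S_j|<|S|$. The function $f$ vanishes on the image for all $t$. Taking the coefficient of $t_1\cdots t_q$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
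Suppose that some $B\times\cT^c$ has a bad sequence, and take $c\ge0$ minimal. Say that a bad sequence $(y_n)$ \emph{has $\rho$ gradients} if there are $f_1,\dots,f_\rho\in\fI$, pure tensors $w_1,\dots,w_\rho$, and coarsenings $\phi_n^a$ such that, for each $n$, the covectors
\[
\nabla_{w_a}f_a(\phi_n^ay_n),\qquad a=1,\dots,\rho,
\]
are linearly independent. Choose $B$ and a bad sequence $y_n=(b_n,T_n)$ with $\rho$ maximal.

\textbf{Step 1: $\rho=c$.} Suppose $\rho<c$. Let $G_n\in\GL_c$ have these covectors as its first $\rho$ rows. Replace $B$ by $B\times\GL_c$ and $y_n$ by $(b_n,G_n,G_nT_n)$, and pull functions back along $(b,G,T)\mapsto(b,G^{-1}T)$. The new sequence is bad, and its $\rho$ gradients are $e_1^*,\dots,e_\rho^*$.

By Lemma~\ref{l:stable} and the minimality of $c$, its ideals $\fI$ are not stable under derivatives with respect to the last tensor. So there are $f\in\fI$ and a pure $w$ with $\langle\nabla_wf,e_c\rangle\notin\fI$. For infinitely many $n$, this function is nonzero at some coarsening of $y_n$. That subsequence has $\rho+1$ gradients, a contradiction.

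\textbf{Step 2.} Pass to a tail on which all $f_a$ are equations. By Lemma~\ref{l:restrict} we may assume that all $y_n$ have formats $O\boxplus\bU_n$ with the same $O$, and that
\[
h=\det\bigl(\nabla_{w_a}f_a\circ\psi^a\bigr)_{a=1}^c
\]
is nonzero at $y_n|_O$ for some coarsenings $\psi^a$. Since $B\times\cT^c(O)$ is Noetherian, finitely many choices of $(\psi^a)$ suffice. So we may assume that one choice works for all $n$.

Let $\cC(\bU)$ consist of the points $y$ of format $O\boxplus\bU$ with $h(y|_O)\ne0$ for which all $f_a$ are equations. Then $(y_n)$ is bad in the functor $\cC$ on $A$-formats. Let $q\geq1$ bound the numbers of factors of the $f_a$. The matrix of gradients is invertible on $\cC$. By Lemma~\ref{l:weight} and induction on the weight, every coordinate on $\cC(\bU)$ is therefore a regular function of $y|_O\in\{h\ne0\}$ and of the coordinates of weight less than $q$. So discarding the other coordinates identifies $\cC$ with an off-diagonal variety. This contradicts Theorem~\ref{t:off}.

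Thus there is no bad sequence, which gives the chain condition and (1). For (2), let $T\notin\cX(\bV)$, so that $f_a(\phi T)\ne0$ for one of the polynomials in (1). Lemma~\ref{l:restrict} gives $T|_O\notin\cX(O)$ for some $O$ in a finite list. Let $n$ bound the numbers and dimensions of the factors in this list, and embed each factor of $O$ in $\CC^n$. The converse holds because the operations in (2) are coarsenings.
\end{proof}

\section{Irreducible components and their dimensions}\label{s:comp}

We next transfer Proposition~\ref{p:cells} to $\Delta$-varieties. Cells, copies and covers are as in Definition~\ref{d:cell}, with $O$ a format and $O\boxplus\bU$ in place of $O\oplus\bU$.

\begin{proposition}\label{p:delta}
Every $\Delta$-variety $\cX\subseteq\cT^c$ is covered by finitely many cells with signatures $N\oplus P(O)^{\oplus\nu}$, where $N$ is bounded and $0\le\nu\le c$. If $c=1$ and $\cX\ne\cT^1$, then the infinite cells can be taken with $\nu=0$.
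\end{proposition}

\begin{proof}
We use Noetherian induction, and may assume that $\cX$ has a point. For a point $T$ of $\cX$, let $L(T)\subseteq(\CC^c)^*$ be the span of all $\nabla_wf(\phi T)$, where $f$ vanishes on $\cX$ and $\phi$ is a coarsening. Let $\rho=\max_T\dim L(T)$. Choose $f_1,\dots,f_\rho$ and pure $w_1,\dots,w_\rho$ that give $\rho$ independent gradients at some point.

Let $\cY\subsetneq\cX$ consist of the $T$ for which the $\nabla_{w_a}f_a(\phi^aT)$ are dependent for all coarsenings $\phi^a$. It is a $\Delta$-variety, so induction applies to it. As in Step~2 above, the other points lie in finitely many open charts
\[
\cC(\bU)=\{T\in\cX(O\boxplus\bU):h(T|_O)\neq0\},
\]
where $h$ is a $\rho\times\rho$ minor of the matrix with rows $\nabla_{w_a}f_a\circ\psi^a$. It suffices to cover each chart.

Let $B=\{h\neq0\}\subseteq\cT^c(O)$. Append standard basis rows to this matrix to obtain a regular map $G:B\to\GL_c$. Write $T=(b,T^+)$ according to~\eqref{e:P}, and use the coordinates $b$ and $(z_1,\dots,z_c)=G(b)T^+$. This change of coordinates is natural in $\bU$ and preserves weights.

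For $T\in\cC(\bU)$, the first $\rho$ rows of $G(b)$ span $L(T)$, by the maximality of $\rho$. Let $f$ vanish on $\cX(O\boxplus\bU)$, and let $j>\rho$. The derivative of $f$ with respect to $z_j$ in a direction $w$ is $\langle\nabla_wf(T),G(b)^{-1}e_j\rangle$, which is zero on $\cC(\bU)$. Such $f$ generate the ideal of $\cC(\bU)$, so Lemma~\ref{l:stable} gives
\[
\cC=\cC'\times(\Af^P)^{\nu},\qquad \nu=c-\rho,\qquad
\cC'=\cC\cap\{z_j=0\text{ for }j>\rho\}.
\]
On $\cC'$, Lemma~\ref{l:weight} expresses each coordinate of $z_1,\dots,z_\rho$ of large weight through $b$ and coordinates of smaller weight. So $\cC'$ is isomorphic to an off-diagonal variety. Cover it by Proposition~\ref{p:cells}, and multiply each cell by $(\Af^P)^\nu$. The results are cells of the required form, because
\[
O\boxplus(O'\oplus\bU)=(O\boxplus O')\boxplus\bU,\qquad
\Af^{P(O)}(O'\oplus\bU)=\Af^{P(O)}(O')\times\Af^{P(O\boxplus O')}(\bU).
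\]

Finally, suppose that $c=\nu=1$ and that $\cC'$ has an infinite cell. Then $\cX$ contains a set $\{b\}\times\Af^P(\bU)$ for $\bU$ with arbitrarily many and arbitrarily large spaces. Projecting each factor to $U_i$ shows that $\cX$ contains all of $U_{A\sqcup I}$. Every tensor is a coarsening of such a tensor, so $\cX=\cT^1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Fix a cover as in Proposition~\ref{p:delta}. Each component of $\cX(\bV)$ is the closure of a copy of a cell, which gives (2).

Each component is stable under the connected group $\prod_i\GL(V_i)$. Two copies of a cell that place its marked set $A$ in the same way differ by an element of this group, by naturality. So a component is determined by a cell and an injection $A\to[p]$. When all $V_i$ are equal, permutations of the factors act transitively on these injections. This gives (1).

Put $n_i=\dim V_i$. Let $u_a=n_a-\dim O_a$ for $a\in A$, and $u_i=n_i-1$ otherwise. A copy of a cell with base $B'$ has dimension
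\begin{equation}\label{e:dim}
\nu\,(n_1\cdots n_p-\dim O_A)+\dim B'+\sum_{\emptyset\ne E\subseteq[p]}\dim N_E\prod_{i\in E}u_i .
\end{equation}
Let all $n_i=n$. For large $p$, the cells with copies in this format are exactly the infinite cells with all $\dim O_a\le n$. As $N$ is bounded, \eqref{e:dim} is $\nu n^p$ plus a polynomial in $p$ of bounded degree. The maximum of finitely many such functions eventually agrees with one of them, which gives (3).
\end{proof}

\section{From equations to hidden variables}\label{s:hidden}

In this section $\cX\subsetneq\cT^1$. We identify two kinds of tensors that $\cX$ cannot contain, and use them to read off the shape of its cells.

Write $\langle r\rangle_E=\sum_{h=1}^r\bigotimes_{i\in E}e_h$ for the unit tensor on a set $E$ of factors. Every tensor is a coarsening of a unit tensor. We may therefore fix $q\ge2$ and $r_0=2^t$, with $t\geq1$, such that $\langle r_0\rangle_{[q]}$ is not in $\cX$. Note that if $T'\otimes T''$ is in $\cX$, where $T''\ne0$ and $T'$ has at least one factor, then $T'$ is in $\cX$.

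\begin{lemma}\label{l:pairs}
Put $n_0=t(q-1)$. A product of $n_0$ tensors $\langle2\rangle_E$, on disjoint sets with $|E|\ge2$, is not in $\cX$.
\end{lemma}

\begin{proof}
Coarsen each of them to two factors. Form $q$ groups, with $t$ of these pairs joining each group to the next. The result is
\[
\sum_{h_1,\dots,h_{q-1}\in[r_0]}e_{h_1}\otimes(e_{h_1}\otimes e_{h_2})\otimes\dots\otimes(e_{h_{q-2}}\otimes e_{h_{q-1}})\otimes e_{h_{q-1}}.
\]
The maps $e_h\otimes e_{h'}\mapsto\delta_{hh'}e_h$ turn it into $\langle r_0\rangle_{[q]}$.
\end{proof}

Let $N_1$ be a finite-dimensional space and $\Lambda=\Sym(N_1)$. For $y_i\in N_1\otimes U_i$ put
\[
x_i=1\otimes1+y_i\in\Lambda\otimes(\CC\oplus U_i).
\]
A linear form $\gamma$ on $\Lambda$ gives a tensor $\gamma(\prod_{i\in J}x_i)\in\bigotimes_{i\in J}(\CC\oplus U_i)$, where the product is taken in $\Lambda$.

\begin{lemma}\label{l:hankel}
Put $d_0=(q-1)(r_0-1)$ and $r_1=d_0^{\dim N_1}$. Suppose that $\gamma(\prod_{i\in J}x_i)$ lies in $\cX$ for all $J\ne\emptyset$ and all choices of $U_i$ and $y_i$. Then $\gamma=\sum_{\mathfrak m}\gamma_{\mathfrak m}$, where $\mathfrak m$ runs over at most $r_1$ maximal ideals of $\Lambda$ and $\gamma_{\mathfrak m}$ vanishes on $\mathfrak m^{r_1}$.
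\end{lemma}

\begin{proof}
Taking $U_i=N_1^*$ and $y_i$ the canonical element gives the multilinear form $(a_i)\mapsto\gamma(\prod a_i)$ on $\Lambda_{\le1}$. By grouping, $\cX$ contains the form $\gamma(a_1\cdots a_q)$ on any $q$ nonzero finite-dimensional subspaces of $\Lambda$. Let $\bar\Lambda$ be the quotient of $\Lambda$ by the ideal $\{a:\gamma(a\Lambda)=0\}$.

Suppose that $1,x,\dots,x^{d_0}$ are independent in $\bar\Lambda$ for some $x\in N_1$. Then every linear form on their span equals $\gamma(\,\cdot\,a)$ for some $a\in\Lambda$. For $h\in[r_0]$, let $a_h$ represent evaluation at $x=h$. Let $L_h(x)$ be the Lagrange polynomials for the nodes $1,\dots,r_0$. The numbers $\gamma(L_{h_1}\cdots L_{h_{q-1}}a_{h_q})$ are the entries of $\langle r_0\rangle_{[q]}$, a contradiction.

So each $x\in N_1$ satisfies a polynomial of degree at most $d_0$ in $\bar\Lambda$, and $\dim\bar\Lambda\le r_1$. Now decompose $\bar\Lambda$ into local algebras.
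\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Counting parameters shows that (ii) implies (iii), and (iii) clearly implies (i). Assume (i), and take a cover as in Proposition~\ref{p:delta}. Tensors in finite cells have bounded order, so they lie in $\Mix_{1,k}$ for a fixed $k$. Consider an infinite cell $\Psi:B'\times\Af^N(\bU)\to\cX(O\boxplus\bU)$, with marked set $A$ and $N$ bounded. Fix $b\in B'$ and put $T=\Psi(b,y)$. No bound below depends on $b$, $y$ or $\bU$.

\textbf{Step 1: Expansion over set partitions.} Let $T_E\in O_{A\setminus E}\otimes U_E$ be the components of $T$. By naturality under scaling each $U_i$, every monomial of $T_E$ is multilinear in components $y_\beta$ whose index sets $\beta$ partition $E$. The only natural endomorphisms of $U_E$ are scalars. Hence
\[
T_E=\sum_{\pi}(\gamma_\pi\otimes\mathrm{id})\Bigl(\bigotimes_{\beta\in\pi}y_\beta\Bigr),
\qquad \gamma_\pi:\bigotimes_{\beta\in\pi}N_\beta\to O_{A\setminus E},
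\]
where $\pi$ runs over the set partitions of $E$. By naturality, the linear maps $\gamma_\pi$ do not depend on $\bU$ and are compatible with relabelling the free indices.

The \emph{core} $\tau$ of $\pi$ consists of the blocks that are not free singletons. Let $E_\tau$ be their union, and let $N_1$ be the value of $N$ on a free singleton. The map $\gamma_\pi$ is symmetric in the free singletons. So the $\gamma_\pi$ with a given core assemble into a linear map
\[
\Bigl(\bigotimes_{\beta\in\tau}N_\beta\Bigr)\otimes\Lambda\longrightarrow O_{A\setminus E_\tau}.
\]
In product bases of $\bigotimes N_\beta$ and $O_{A\setminus E_\tau}$, its entries are linear forms $\gamma$ on $\Lambda$, which we call the \emph{coefficients} of $\tau$. Choose bases for one core in each relabelling class and transport them to the others. Then equivalent cores have the same coefficients. With $x_i=1\otimes1+y_{\{i\}}$ we obtain
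\begin{equation}\label{e:core}
T=\sum_\tau\sum_\gamma T_{\tau,\gamma}\otimes\gamma\Bigl(\prod_{i\in I\setminus E_\tau}x_i\Bigr),
\qquad T_{\tau,\gamma}\in V_{A\cup E_\tau}.
\end{equation}

\textbf{Step 2: Isolating one coefficient.} Let $\gamma\neq0$ be the coefficient of $\tau$ given by a basis vector $\bigotimes_\beta n_\beta$ and a pure covector $o$ on $O_{A\setminus E_\tau}$. We evaluate $\Psi(b,\cdot)$ at a test point. Take $U_i=\CC^2$ for $i\in E_\tau$, and $y_\beta=n_\beta\otimes\langle2\rangle_\beta$ for $\beta\in\tau$. Take any further set $J$ of free indices with arbitrary $y_{\{i\}}$, and let all other components be zero.

Project each factor in $E_\tau$ to $U_i$, and contract $A\setminus E_\tau$ with $o$. Only partitions with core $\tau$ survive, so $\cX$ contains
\[
\bigotimes_{\beta\in\tau}\langle2\rangle_\beta\otimes\gamma\Bigl(\prod_{i\in J}x_i\Bigr).
\]
The first factor is nonzero, so Lemma~\ref{l:hankel} applies to $\gamma$. The second can be made nonzero, so Lemma~\ref{l:pairs} shows that $\tau$ has fewer than $n_0$ blocks of size at least two. Since $N$ is bounded, $|A\cup E_\tau|$ is at most a constant $k_0$. In particular, only boundedly many distinct nonzero coefficients occur.

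\textbf{Step 3: Collecting terms.} Decompose these coefficients by Lemma~\ref{l:hankel}. In total, boundedly many maximal ideals $\mathfrak m$ occur. For $i\in I$, let $v_{\mathfrak m,i}\in V_i$ be the reduction of $x_i$ modulo $\mathfrak m$, so that $x_i-v_{\mathfrak m,i}\in\mathfrak m\otimes V_i$. Then
\[
\gamma_{\mathfrak m}\Bigl(\prod_{i\in J}x_i\Bigr)
=\sum_{S\subseteq J,\ |S|<r_1}\gamma_{\mathfrak m}\Bigl(\prod_{i\in S}(x_i-v_{\mathfrak m,i})\Bigr)\otimes\bigotimes_{i\in J\setminus S}v_{\mathfrak m,i}.
\]
Substitute this into~\eqref{e:core} and collect the terms with the same $\mathfrak m$. We find $T\in\Mix_{r,\,k_0+r_1}$, where $r$ bounds the number of ideals. There are finitely many cells, so (ii) follows.
\end{proof}

\section{Connections to Noetherianity up to symmetry}\label{s:rel}

For bounded flattening rank, the chain condition of~\cite{DK} uses only permutations, linear maps on single factors, and contractions. In general these operations do not suffice, so grouping is essential in Theorem~\ref{A}.

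\begin{example}
Let $\cX_n$ be the closure of the tensors $\sum_{|S|\le2}T_S\otimes\bigotimes_{i\notin S}v_i$ for which the pairs $S$ with $T_S\ne0$ form a graph with no cycle of length at most $n$. These families descend and are preserved by the three operations just listed.

In the format with $n$ factors $\CC^2$, the graphs allowed in $\cX_n$ are forests. So its dimension there is at most $n+(1+n+(n-1))=3n$. Identify the tensor space with $\CC[x_1,\dots,x_n]/(x_1^2,\dots,x_n^2)$. Then $\cX_{n-1}$ contains $F\prod_i(1+a_ix_i)$ for all $F$ in the span of $1$, the $x_i$ and the $x_ix_{i+1}$, with indices modulo $n$.

For $n\ge5$, this parametrization has injective differential at $a=0$, $F=\sum x_ix_{i+1}$. Indeed, $a_i$ is the coefficient of $x_ix_{i+2}x_{i+3}$ in $F\sum_ja_jx_j$. Thus $\cX_{n-1}$ has dimension at least $3n+1$ in this format, and the chain does not stabilize.
\end{example}

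Several ideas above come from earlier work. Differentiating an equation to eliminate a top-degree summand is Draisma's method~\cite{Dr19}. Proposition~\ref{p:cells} is modelled on the shift and decomposition theorems of Bik, Draisma, Eggermont and Snowden~\cite{BDES}. The passage from unbounded to bounded degree on an open set was used by Nekrasov for the infinite wedge~\cite{Ne}, and by Chiu, Draisma, Eggermont, Seynnaeve and Tairi for half-spin representations~\cite{CDEST}. Those arguments end in a polynomial functor, whereas ours ends in off-diagonal tensors and needs Theorem~\ref{t:off}. Off-diagonal tensors of bounded rank, under permutations alone, are studied in~\cite{DEFM}. Finally, Theorem~\ref{C} is a counterpart for unbounded order of the theorem of Bik, Draisma and Eggermont that a functorial equation bounds the strength of tensors of fixed order~\cite{BDE}.

\end{document}
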